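\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}
\newcommand{\step}[1]{\vskip 5pt\noindent{\bf Step #1.}}

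\begin{document}

\title[Prym varieties and the Novikov--Veselov equation]
{Abelian Functions, Prym Varieties and the Novikov--Veselov Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the analogue for Prym varieties of Novikov's conjecture. An
indecomposable principally polarized Abelian variety whose theta function
solves the Novikov--Veselov equation is shown to be a Prym variety, unless
it has an involution other than $\pm1$. The exception cannot be removed:
in every dimension $g\ge9$ we construct solutions which are not Prym
varieties, nor limits of Prym varieties.
\end{abstract}

\maketitle

\section*{Introduction}

Abelian functions attached to algebraic curves satisfy differential
equations which general Abelian functions do not. Novikov conjectured that
one such equation, that of Kadomtsev and Petviashvili, singles out the
Jacobians among all indecomposable principally polarized Abelian
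varieties. This was proved by Shiota \cite{sh86}.

After the Jacobians, the next class to consider is that of Prym varieties.
Veselov and Novikov \cite{vn84} found that the theta function of the Prym
variety of a double cover with two branch points solves the equation
\begin{equation}\label{NV}
 u_t=a\,(u_{xx}+3uv)_x+b\,(u_{yy}+3uw)_y,\qquad v_y=u_x,\quad w_x=u_y,
\end{equation}
by means of the formulae
\begin{equation}\label{uvw}
 u=2\p_x\p_y\log\theta+c,\qquad v=2\p_x^2\log\theta,\qquad
 w=2\p_y^2\log\theta .
\end{equation}
Here $\theta=\theta(z+xU+yV+tW)$, the point $z$ is arbitrary, and $U$,
$V$, $W$, $c$ are constant. The usual normalization is $a=b=1$; we allow
any $(a,b)\ne(0,0)$. The analogue of Novikov's conjecture asks whether,
conversely, an indecomposable principally polarized Abelian variety with
this property must be a Prym variety.

Taimanov \cite{ta87,ta97} showed that the equation describes these Prym
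varieties up to possible extra irreducible components. Shiota \cite{sh89}
obtained characterizations by the Novikov--Veselov and BKP equations under
additional assumptions, and gave a counterexample for the BKP equation.
Krichever \cite{kr06} proposed a characterization by the auxiliary
operator $\p_x\p_y+u$ alone. A discrete counterpart, for unramified
covers, is due to Grushevsky and Krichever \cite{gk10}.

We answer the question in two theorems. The first main Theorem \ref{T1}
says that a solution comes from a Prym variety, unless the polarized
Abelian variety has a non-trivial involution fixing $U$. Nothing is
assumed about the singularities of the theta divisor, or about the
subvariety generated by the flows. The second main Theorem \ref{T2} shows
that the conjecture as it stands is false in every dimension $g\ge9$. So
the extra components do exist, and they consist of varieties with an extra
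involution. Their dimension can be quadratic in $g$, whereas the Prym
locus has dimension at most $3g$.

Our examples also satisfy the condition on the theta divisor (Definition
\ref{logfree}) which is one form of the criterion of \cite{kr06}. That
form of the criterion therefore needs a supplementary hypothesis, and
Theorem \ref{T1} supplies one. No result of \cite{kr06} or \cite{sh89} is
used below.

The route from the theta divisor to wave operators, and from these to
commuting differential operators, is that of Shiota \cite{sh86} and
Krichever \cite{kr06,kr10}. The new point is the comparison of
polarizations. We split the class of $2\Theta$ into two semi-positive
parts, one of which is degenerate along $U$, and such a splitting is the
same thing as an involution. The idea of looking for counterexamples among
varieties containing an Abelian subvariety of degree two goes back to
Beauville and Debarre \cite{bd87}, who used elliptic curves in this way
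for the quadrisecant problem.

Some questions remain. Theorem \ref{T1} restricts the involutions which
can occur, but we do not list all the exceptional solutions. We also make
no claim that $9$ is the least dimension of a counterexample.

Sections \ref{Basic} and \ref{Abelian} fix the notation. In Section
\ref{Expansion} we expand (\ref{NV}) along the theta divisor. Wave
operators are constructed locally in Section \ref{Wave} and globalized in
Section \ref{Global}, and commuting operators are obtained in Section
\ref{Commuting}. Sections \ref{Curve} and \ref{Involution} treat the
spectral curve and its involution. The two main Theorems occupy Sections
\ref{Main1} and \ref{Main2}; the proof of the second uses only Sections
\ref{Basic}--\ref{Expansion}.

\tableofcontents

\section{Abelian varieties and Prym varieties}\label{Basic}

Throughout, $(X,\Theta)$ is an indecomposable principally polarized
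Abelian variety, with $X=\CC^g/\Lambda$ and $g\ge2$. We take $\Theta$
symmetric, and denote by $h$ its Hermitian form and by $\theta$ its
canonical theta function \cite{bl04}. An {\it automorphism} of
$(X,\Theta)$ is a group automorphism preserving $h$.

The divisor $\Theta$ is reduced, irreducible and ample. Hence, for a
vector $T\ne0$, the derivative $\p_T\theta$ does not vanish identically on
$\Theta$, and $\p_T$ raises the order of any pole along $\Theta$. We shall
often use the following consequence, for a function $f$ on an open subset
of $X$ with poles only along $\Theta$:
\begin{equation}\label{nopole}
 \text{if $\p_Tf$ is holomorphic, then so is $f$.}
\end{equation}

Let $C$ be a smooth connected projective curve with an involution $\sigma$
having $2m\ge2$ fixed points, and let $h_C$ be the Hermitian form of its
Jacobian $J$. Group the fixed points into pairs, and let $\hat C$ be the
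nodal curve obtained by identifying the points of each pair. Then
$\hat C\to\hat C/\sigma$ is an admissible cover in the sense of Beauville
\cite{be77}. Its Prym variety is the quotient of the anti-invariant part
of the tangent space of $J$ by the lattice
\begin{equation}\label{lattice}
 (1-\sigma)H_1(\hat C,\mathbb Z)\subset H_1(C,\mathbb Z),
\end{equation}
and $\frac12h_C$ is a principal polarization on it.

\begin{definition}\label{prym}
We call a principally polarized Abelian variety of this form the {\it Prym
variety of an irreducible curve}.
\end{definition}

For $m=1$ these are the varieties used by Veselov and Novikov, and those
with $m>1$ are limits of them. All lie in the closure $\mathcal P_g$ of
the locus of Prym varieties of unramified double covers of curves of genus
$g+1$. We have $\dim\mathcal P_g\le3g$.

\begin{lemma}\label{split}
Suppose that $2h=h_1+h_2$, where $h_1$ and $h_2$ are semi-positive
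Hermitian forms of line bundles on $X$, and that $h_2(U,U)=0$ for some
$U\ne0$. Define $\iota$ by $h_1(S,T)=h((1+\iota)S,T)$. Then $\iota$ is an
automorphism of $(X,\Theta)$ with $\iota^2=1$ and $\iota U=U$.
\end{lemma}

\begin{proof}
Since $h$ is principal, $\iota$ preserves $\Lambda$. It is self-adjoint,
its eigenvalues lie in $[-1,1]$, and it fixes $U$. Thus $e=1-\iota^2$ has
eigenvalues in $[0,1]$. The product of the non-zero eigenvalues of $e$ on
$\Lambda$ is an integer, so they all equal $1$. Hence $e$ is an orthogonal
projector preserving $\Lambda$, and it splits $(X,\Theta)$ as a product.
As $eU=0$, indecomposability gives $e=0$.
\end{proof}

\section{Abelian functions and the Novikov--Veselov equation}\label{Abelian}

Let $\varGamma(n\Theta)$ be the space, of dimension $n^g$, of functions on
$X$ with poles of order at most $n$ along $\Theta$ and no others. Let
$\cA$ be the union of these spaces. For vectors $S$, $T$ we put
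\[
 \wp_{ST}=-\p_S\p_T\log\theta,\qquad
 Q_{SSST}=\wp_{SSST}-6\wp_{SS}\wp_{ST},
\]
where further subscripts on $\wp$ denote further derivatives. For fixed
$z$, the function $f_z(z')=\theta(z+z')\theta(z-z')$ is a theta function
for $2\Theta$, and
\begin{equation}\label{hirota}
 \p_S\p_Tf_z(0)=-2\theta(z)^2\wp_{ST}(z),\qquad
 \p_S^3\p_Tf_z(0)=-2\theta(z)^2Q_{SSST}(z).
\end{equation}
These bilinear expressions go back to Baker \cite{ba07}; see \cite{eemop}
for the $Q$-functions in this notation.

We fix linearly independent vectors $U$, $V$, and write $\p_x=\p_U$,
$\p_y=\p_V$, $\p_t=\p_W$.

\begin{definition}\label{solves}
We say that $\theta$ {\it solves the Novikov--Veselov equation} if the
functions (\ref{uvw}) satisfy (\ref{NV}) for some $W$, some $c$ and some
$(a,b)\ne(0,0)$. Equivalently, we have in $\varGamma(3\Theta)$ the linear
relation
\begin{equation}\label{NVwp}
 \wp_{UVW}=a\,\p_U\big(Q_{UUUV}+3c\,\wp_{UU}\big)
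          +b\,\p_V\big(Q_{VVVU}+3c\,\wp_{VV}\big).
\end{equation}
\end{definition}

Multiplying $\theta$ by the exponential of a quadratic form only changes
$c$ and $W$. So Riemann's theta function may be used instead.

\section{Expansion along the theta divisor}\label{Expansion}

Let
\[
 H=\p_x\p_y+u,\qquad u=c-2\wp_{UV}.
\]
Take a point $z\in\Theta$ at which $\theta_x\theta_y\ne0$. Near this point
the zeros of $\theta(z+xU+yV+tW)$ are given by $y=q(x,t)$. We put $s=y-q$
and $p=q_x\ne0$, and expand in powers of $s$ with coefficients depending
on $x$ and $t$. A prime denotes the $x$-derivative of a coefficient, so
that $\p_x(fs^n)=f's^n-npfs^{n-1}$. We have
\begin{equation}\label{uexp}
 u=2p\,s^{-2}+u_0+u_1s+\cdots .
\end{equation}

\begin{definition}\label{logfree}
The operator $H$ is {\it free of logarithms} if, at all such points, the
quantity
\[
 \rho=u_1-\Big(\frac{u_0}{2p}\Big)'
\]
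vanishes identically.
\end{definition}

\begin{prop}\label{NVlog}
If $\theta$ solves the Novikov--Veselov equation, then $H$ is free of
logarithms.
\end{prop}

\begin{proof}
From (\ref{uvw}),
\[
 v=-2p^2s^{-2}-2p's^{-1}+v_0+v_1s+\cdots,\qquad
 w=-2s^{-2}+w_0+w_1s+\cdots .
\]
The constant terms of $v_y=u_x$ and $w_x=u_y$ give $v_1=u_0'-pu_1$ and
$pw_1=w_0'-u_1$. In $u_{xx}+3uv$ and $u_{yy}+3uw$ the poles of orders four
and three cancel. We write their polar parts as
$\alpha_1s^{-2}+\beta_1s^{-1}$ and $\alpha_2s^{-2}+\beta_2s^{-1}$,
respectively. Then
\begin{align*}
 \beta_1&=6(pv_1-p'u_0-p^2u_1)=-12p^2\rho,\\
 \alpha_2&=6(pw_0-u_0),\qquad \beta_2=6(pw_1-u_1)=6(w_0'-2u_1),
\end{align*}
so that $\beta_2-(\alpha_2/p)'=-12\rho$. The coefficients of $s^{-3}$ and
$s^{-2}$ in (\ref{NV}) give
\[
 2q_t=a\alpha_1-b\alpha_2/p,\qquad
 2q_t'=a\alpha_1'+ap\beta_1-b\beta_2 .
\]
Subtracting the derivative of the first relation from the second, we find
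\[
 (b-ap^3)\,\rho=0 .
\]
On $\Theta$ we have $(b-ap^3)\theta_y^3=a\theta_x^3+b\theta_y^3$. This is a
product of three derivatives of $\theta$ along non-zero vectors, so it
does not vanish identically on $\Theta$. Hence $\rho=0$.
\end{proof}

{\it From here to the end of Section \ref{Involution} we assume only that
$H$ is free of logarithms.}

\begin{lemma}\label{residue}
Let $\xi$ have at most a simple pole at $s=0$, and suppose that $H\xi$ has
no term in $s^{-1}$. Then any solution of $\p_y\tilde\xi=-H\xi$ has the
same two properties.
\end{lemma}

\begin{proof}
For $\xi=\alpha s^{-1}+\beta+\gamma s+\cdots$ we have
\[
 H\xi=(2p\beta-\alpha')s^{-2}+(2p\gamma+u_0\alpha)s^{-1}
      +(\gamma'+u_0\beta+u_1\alpha)+\cdots .
\]
By hypothesis $\gamma=-u_0\alpha/(2p)$. So $\tilde\xi$ has at most a
simple pole, with $\tilde\alpha=2p\beta-\alpha'$ and
$\tilde\gamma=-(\gamma'+u_0\beta+u_1\alpha)$. It follows that
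$2p\tilde\gamma+u_0\tilde\alpha=-2p\alpha\rho=0$.
\end{proof}

\section{Wave operators}\label{Wave}

We use formal pseudo-differential operators in $\p=\p_x$. For such an
operator $P$, we write $P_y$ for its coefficientwise derivative, $P_+$ for
its differential part, $P^*$ for its formal adjoint, and $\res P$ for its
coefficient of $\p^{-1}$. We put $P_-=P-P_+$ and $M=\p^{-1}\circ u$.

\begin{definition}
A {\it wave operator} on an open subset of $X$ is an operator
$\Phi=\sum_{n\ge0}\xi_n\p^{-n}$, with $\xi_0=1$, whose coefficients have at
most simple poles along $\Theta$ and no others, and which satisfies
$\Phi_y+M\Phi=0$. This equation is equivalent to
\begin{equation}\label{recursion}
 \p_y\xi_{n+1}=-H\xi_n\qquad(n\ge0).
\end{equation}
\end{definition}

If $\Phi$ and $\Phi'$ are wave operators, then $G=\Phi^{-1}\Phi'$
satisfies $G_y=0$. By (\ref{nopole}) its coefficients are holomorphic.

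Let $Y$ be the smallest Abelian subvariety of $X$ tangent to $V$, and let
\[
 \Sigma=\{z\in X\mid z+Y\subset\Theta\}.
\]
This is a proper closed subset of $\Theta$, so it has codimension at least
two in $X$.

\begin{lemma}\label{local}
A wave operator exists near each point of $X\setminus\Sigma$.
\end{lemma}

\begin{proof}
If $z\notin\Sigma$, then $\theta(z+yV)\not\equiv0$. Choose linear
coordinates $(y,z')$ with $\p_V=\p/\p y$, and a polydisc
$\{|y|\le\varepsilon\}\times O$ about $z$ such that $\theta\ne0$ for
$|y|=\varepsilon$. Define $\xi_{n+1}=-\int_\varepsilon^yH\xi_n\,dy$.

For general $z'$, all the zeros of $\theta$ in the disc are of the kind
considered in Section \ref{Expansion}. The function $H\xi_0=u$ has no
residues there. By Lemma \ref{residue} and induction, neither has
$H\xi_n$. Integrals over loops therefore vanish for general $z'$, and for
all $z'$ by continuity. So $\xi_{n+1}$ is single-valued off $\Theta$. The
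function $\theta\xi_{n+1}$ is holomorphic outside a subset of codimension
two, hence everywhere.
\end{proof}

Let $\Delta_n$ be the Wronskian, with respect to $y$, of
$\xi_0,\dots,\xi_n$. A change of wave operator adds to each $\xi_m$ a
combination of the earlier ones with coefficients independent of $y$. So
$\Delta_n$ is well defined on $X\setminus\Sigma$, and $\Delta_n\in\cA$ by
Hartogs' theorem. We have $\Delta_1=-u\ne0$. The next lemma deals with the
classical situation in which the Laplace sequence of $H$ terminates.

\begin{lemma}\label{terminate}
If some $\Delta_n$ vanishes identically, then $(X,\Theta)$ has an
automorphism $\iota$ with $\iota^2=1$, $\iota U=U$ and $\iota V=-V$.
\end{lemma}

\begin{proof}
Choose $n\ge1$ with $\Delta_n\ne0$ and $\Delta_{n+1}=0$, and put
$\eta_m=\p_y\xi_m$. Near a general point, let
\[
 D=\p_y^n+d_1\p_y^{n-1}+\cdots,\qquad d_1=-\p_y\log\Delta_n,
\]
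be the operator annihilating $\eta_1,\dots,\eta_n$. It also annihilates
$\eta_0=0$ and $\eta_{n+1}$. Apply $D$ to the relation
$\eta_{m+1}=-\p_x\eta_m-u\xi_m$, and use $D\p_x\eta_m=-D_x\eta_m$. We find
that $D_x\p_y-D\circ u$ annihilates $\xi_0,\dots,\xi_n$. Its order in
$\p_y$ is at most $n$, so it is zero. In particular $\p_xd_1=u$, that is,
\[
 \p_x\p_y\log(\Delta_n\theta^2)=-c .
\]

If $f=0$ is a local equation of a component of the divisor of
$\Delta_n\theta^2$, the absence of a double pole shows that $f_xf_y$
vanishes on it. So each component is invariant under translation along $U$
or along $V$. As $\Theta$ is not, the divisor is effective. Write it as
$N_1+N_2$, with $N_1$ invariant along $V$ and $N_2$ invariant along $U$,
and apply Lemma \ref{split} to their forms. Since $h_1(V,V)=0$, we get
$\iota V=-V$.
\end{proof}

\section{Operators with Abelian coefficients}\label{Global}

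The map $\delta P=P_y+[M,P]$ is a derivation. We put
\[
 \cZ=\{P\in\cA((\p^{-1}))\mid \delta P=0\}.
\]
For a wave operator $\Phi$ we have
$(\Phi^{-1}P\Phi)_y=\Phi^{-1}(\delta P)\Phi$. So $\delta P=0$ if and only
if $\Phi^{-1}P\Phi$ is independent of $y$, and then its coefficients are
holomorphic.

\begin{prop}\label{lax}
If no $\Delta_n$ vanishes identically, then $\cZ=\CC((L^{-1}))$ for an
operator $L=\p+\cdots$ of order one.
\end{prop}

\begin{proof}
We give the proof in four steps.

\step1 We first patch the local wave operators along a coset of $Y$. A
coset which is not contained in $\Theta$ has a neighbourhood $Y\times Z$,
where $Z$ is a small ball in a complement of the tangent space of $Y$. Let
$\mathcal C$ be the sheaf of smooth functions on $Y\times Z$ which are
holomorphic along $Z$. Put $e_0=\p_y$, and let $e_1,\dots,e_d$ be a basis
of the constant antiholomorphic vector fields on $Y$. These fields commute
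with one another and with $\p$.

After shrinking $Z$, Lemma \ref{local} gives wave operators $\Phi_j$ on
sets $O_j\times Z$, where the $O_j$ form a finite cover of $Y$. Take a
partition of unity $\{\chi_j\}$ on $Y$, and put
$\Phi=\sum\Phi_j\circ\chi_j$. On $O_j\times Z$ we have
\begin{equation}\label{smooth}
 \Phi=\Phi_jg_j,\qquad g_j\in1+\mathcal C[[\p^{-1}]]\p^{-1}.
\end{equation}
The operators $\omega_i=g_j^{-1}e_i(g_j)$, for $0\le i\le d$, do not depend
on $j$. They have negative order, and satisfy
\begin{equation}\label{flat}
 e_i(\omega_l)-e_l(\omega_i)+[\omega_i,\omega_l]=0 .
\end{equation}

\step2 We may arrange that the $\omega_i$ are constant along $Y$. Suppose
that this holds for the coefficients of $\p^{-m}$ with $m<n$, and let
$f_i$ be the coefficient of $\p^{-n}$ in $\omega_i$. By (\ref{flat}), each
$e_if_l-e_lf_i$ is constant along $Y$. Expansion in Fourier series on $Y$
gives $f_i=\bar f_i+e_if$, where $\bar f_i$ is the mean of $f_i$ and $f$ is
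a section of $\mathcal C$. Replacing $\Phi$ by $\Phi(1-f\p^{-n})$ changes
$f_i$ to $\bar f_i$, and leaves the earlier coefficients unchanged. The
infinite product of these corrections converges formally. After this
normalization, (\ref{flat}) says that the $\omega_i$ commute.

We also note the following. Let $\omega_i$ and $\omega_i'$ have negative
order and be constant along $Y$, and let $G$ have coefficients in
$\mathcal C(Y\times Z)$. Then
\begin{equation}\label{rigid}
 e_i(G)=G\omega_i'-\omega_iG\ \text{ for all $i$}
 \quad\Longrightarrow\quad G\omega_i'=\omega_iG\ \text{ for all $i$}.
\end{equation}
Indeed, if all the $e_if$ are constant along $Y$, then so is $f$. By
descending induction every coefficient of $G$ is constant along $Y$.

\step3 Put $K_i=\Phi\,\omega_i\Phi^{-1}$. Since the $\omega_i$ commute,
$g_j\omega_ig_j^{-1}$ is killed by $e_0,\dots,e_d$. It is therefore
holomorphic and independent of $y$. So $K_i$ is meromorphic, with poles
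only along $\Theta$, and $\delta K_i=0$.

Any other normalized operator of the form (\ref{smooth}) is $\Phi G$, with
$G$ as in (\ref{rigid}), and so it gives the same $K_i$. Hence the $K_i$
are defined on the whole of $X\setminus\Sigma$, and $K_i\in\cZ$ by
Hartogs' theorem. The leading coefficient of $K_i$ is that of $\omega_i$.
It has no poles, so it is constant.

Suppose that all the $K_i$ vanish. Then $\Phi$ is a wave operator on
$Y\times Z$. On each coset of $Y$, its coefficients are sections of the
restriction of $\cO(\Theta)$. These form a space of fixed finite dimension,
so $\Delta_n=0$ for large $n$, contrary to hypothesis.

\step4 Thus a constant multiple $K$ of some $K_i$ has the form
$\p^{-n}+\cdots$ with $n>0$. Let $L=\p+\cdots$ be the operator with
coefficients in $\cA$ such that $L^{-n}=K$. A derivation which kills $L^n$
kills $L$, as one sees from the leading term. So $L\in\cZ$.

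Let $P\in\cZ$. The operator $G=\Phi^{-1}P\Phi$ has coefficients in
$\mathcal C$, and $e_i(G)=[G,\omega_i]$. By (\ref{rigid}) it commutes with
the $\omega_i$. So $P$ commutes with $K$, and hence with $L$. The leading
coefficient of $P$ is then killed by $\p$, and is constant by
(\ref{nopole}). Subtracting multiples of powers of $L$ in turn, we obtain
$P\in\CC((L^{-1}))$.
\end{proof}

\section{Commuting differential operators}\label{Commuting}

In Sections \ref{Commuting}--\ref{Involution} we assume that no $\Delta_n$
vanishes identically. We use the anti-involution $P^\natural=\p^{-1}P^*\p$
of the BKP theory \cite{djkm82}. Since $M^\natural=-M$, it preserves $\cZ$.
Replacing $L$ by $\frac12(L-L^\natural)$, we may assume that
\begin{equation}\label{skew}
 L^\natural=-L,\qquad\text{and hence}\qquad L=\p+l_1\p^{-1}+\cdots .
\end{equation}
Locally $L=\Phi G\Phi^{-1}$, with $\Phi$ a wave operator and $G$
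holomorphic. So $l_1+\p_x\xi_1$ is holomorphic. By (\ref{recursion}) and
(\ref{nopole}), so is $\xi_1+2\p_x\log\theta$. Therefore
\begin{equation}\label{l1}
 l_1=2\p_x^2\log\theta+\text{constant}.
\end{equation}
We define
\[
 R=\{f\in\CC((k^{-1}))\mid f(L)\text{ is a differential operator}\}.
\]

\begin{lemma}\label{ring}
The ring $R$ contains elements of every sufficiently large order in $k$,
and is stable under $k\mapsto-k$. For $f\in R$, the coefficient of $\p^0$
in $f(L)$ is constant.
\end{lemma}

\begin{proof}
Let $P=\sum p_n\p^n\in\cZ$, and let $\Phi$ be a local wave operator. We
have $(\Phi^\natural\Phi)_y=0$, so $\Phi^\natural\Phi$ is holomorphic. It
follows that $P\p^{-1}=\Phi G\Phi^*$ with $G$ holomorphic. This is a sum of
terms $f\p^n\circ\tilde f$, in which $f$ and $\tilde f$ have at most simple
poles. Reading off the coefficients of $\p^{-1}$ and $\p^{-2}$, we get
\[
 p_0\in\varGamma(2\Theta),\qquad p_{-1}\in\varGamma(3\Theta).
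\]
These spaces have finite dimension. So for every large $n$ there is a
polynomial $P$ in $L$, of degree $n$, with $p_0=p_{-1}=0$.

For such a $P$, the operator $\delta(P_+)=-\delta(P_-)$ has order at most
$-2$. On the other hand $P_+M$ is a differential operator, and
$(MP_+)_-=\p^{-1}\circ f$ for a function $f$. Hence
$\delta(P_+)=\p^{-1}\circ f$, which forces $f=0$. Thus $P_+\in\cZ$, and
Proposition \ref{lax} gives the first assertion.

Now let $P\in\cZ$ be any differential operator. The negative part of
$\delta P=0$ reads $\p^{-1}\circ f=p_0\,\p^{-1}\circ u$ for some $f$. Its
first two coefficients give $f=p_0u$ and $f_x=p_0u_x$. So $p_0$ is
constant, and then $P^\natural$ is again a differential operator. By
(\ref{skew}), $R$ is stable under $k\mapsto-k$.
\end{proof}

\section{The spectral curve}\label{Curve}

We recall the classical theory of commuting ordinary differential
operators of rank one, due to Burchnall, Chaundy and Krichever. We need it
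in the form given by Mumford \cite{mu78} and by Segal and Wilson
\cite{sw85}, which allows singular curves. It is applied to the
restriction of $L$ to the line $z+xU$, for $z\notin\Theta$.

\begin{enumerate}
\item[S1.] $R$ is the ring of functions on $C_0\setminus\{\infty\}$, where
$C_0$ is an integral projective curve and $\infty$ is a smooth point with
formal parameter $k^{-1}$.
\item[S2.] Write $L=\Psi\p\Psi^{-1}$ near $x=0$, with
$\Psi=1+O(\p^{-1})$. Let $\cW_z$ be the span of the series
$\psi_i=(\p^i\Psi e^{kx})|_{x=0}=k^i+\cdots$, $i\ge0$. Then $\cW_z$ is an
$R$-module. It is the module of sections over $C_0\setminus\{\infty\}$ of a
torsion-free sheaf $\cF_z$ of rank one with $H^0(\cF_z)=H^1(\cF_z)=0$.
\item[S3.] There is a one-parameter subgroup $x\mapsto\cN_x$ of
$\Pic^0(C_0)$, holomorphically trivialized over $C_0\setminus\{\infty\}$,
such that $\cF_{z+xU}\cong\cF_z\otimes\cN_x$ whenever $z+xU\notin\Theta$.
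Its tangent vector is, up to sign, the class of the polar part $k$.
\item[S4.] If the determinant of the complex $R\Gamma(\cF_z\otimes\cN_x)$
vanishes to order $n$ at $x_0$, then $l_1=-n(x-x_0)^{-2}+O(1)$ there.
\end{enumerate}

The module $\cW_z$ is the fibre at $z$ of the filtered free $\cA$-module
$\cA[\p]$, on which $R$ acts by right multiplication. So the $\cF_z$ form a
flat algebraic family $\cF$ over $X\setminus\Theta$.

Let $\nu:C\to C_0$ be the normalization, $\mathfrak c\subset C$ the
conductor divisor, and $J$ the Jacobian of $C$. Over the generic point of
$X$, the sheaf $\nu^*\cF/\text{torsion}$ is a line bundle. We extend it to
a line bundle $\cL$ on $X\times C$, trivial on $X\times\{\infty\}$. The
morphism $z\mapsto\cL_z$ is a translate of a homomorphism
\[
 \varphi:X\to J .
\]
We denote by $\varphi^\dagger:J\to X$ its adjoint with respect to $h$ and
$h_C$. By S3 and continuity,
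\begin{equation}\label{flow}
 \cL_{z+xU}\cong\cL_z\otimes\nu^*\cN_x
\end{equation}
for all $z$ and $x$. In particular $\varphi(U)$ is tangent at $\infty$ to
the Abel image of $C$.

\begin{prop}\label{polar}
The endomorphism $\iota=\varphi^\dagger\varphi-1$ is an automorphism of
$(X,\Theta)$, with $\iota^2=1$ and $\iota U=U$.
\end{prop}

\begin{proof}
\step1 Let $\cE$ be the vector bundle on $X$ with fibres
$H^0(\cL_z|_{\mathfrak c})$. For general $z$ we have
\[
 \nu_*\cL_z(-\mathfrak c)\subset\cF_z\subset\nu_*\cL_z ,
\]
so $\cF_z$ is the preimage of a subspace $\cS_z\subset\cE_z$. These
subspaces define a saturated subsheaf $\cS\subset\cE$. It is a subbundle
over an open set $X'$ whose complement has codimension at least two. Over
$X'$, the kernel $\cF'$ of $\nu_*\cL\to\cE/\cS$ is a flat family of
torsion-free sheaves of rank one.

The families $\cF$ and $\cF'$ have isomorphic fibres at the generic point
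of any prime divisor other than $\Theta$. To see this, rescale the generic
isomorphism so that it is regular and non-zero there. A non-zero map
between torsion-free sheaves of rank one with the same Euler
characteristic is an isomorphism.

For general $(z,x)$ the isomorphism (\ref{flow}), which is unique up to a
scalar, identifies $\cF'_{z+xU}$ with $\cF'_z\otimes\cN_x$. By continuity
it does so whenever $z$ and $z+xU$ both lie in $X'$.

\step2 The line bundle $(\det R\Gamma(\cF'))^{-1}$ on $X'$ has a canonical
section, because $\chi(\cF'_z)=0$. By S2 and Step 1, its divisor is a
multiple of $\Theta$. Restrict it to a line $z+xU$ through a general point
of $\Theta$. Then S4 and (\ref{l1}) show that the divisor is $2\Theta$.

On the other hand
$\det R\Gamma(\cF')=\det R\Gamma(\cL(-\mathfrak c))\otimes\det\cS$. For a
Poincar\'e bundle normalized at a point, the inverse of the determinant of
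cohomology has the class of the theta divisor (\cite{acgh}, Chap.\ VII).
Hence
\begin{equation}\label{sum}
 2h=\varphi^*h_C+h_2,
\end{equation}
where $h_2$ is the Hermitian form of $(\det\cS)^{-1}$.

\step3 Choose a chain of divisors
$0=\mathfrak c_0<\mathfrak c_1<\cdots<\mathfrak c_n=\mathfrak c$, adding one
point at a time. Let $\cE_i\subset\cE$ consist of the sections vanishing on
$\mathfrak c_i$. Each quotient $\cE_{i-1}/\cE_i$ is isomorphic to
$\cL|_{X\times\{P\}}$ for a point $P$ of $\mathfrak c$, and so lies in
$\Pic^0(X)$.

Let $I(z)$ be the set of $i$ such that
$\cS_z\cap\cE_{i-1,z}\ne\cS_z\cap\cE_{i,z}$, and let $I$ be its generic
value. The corresponding Pl\"ucker coordinate is a map of line bundles on
$X'$,
\[
 \det\cS\longrightarrow\bigotimes_{i\in I}\cE_{i-1}/\cE_i ,
\]
which vanishes exactly where $I(z)\ne I$. Its divisor $N$ is effective, and
has Hermitian form $h_2$.

Now (\ref{flow}) gives an isomorphism $\cE_z\to\cE_{z+xU}$ which preserves
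the flags. By Step 1 it carries $\cS_z$ to $\cS_{z+xU}$. So $I(z+xU)=I(z)$,
and $N$ is invariant along $U$. Thus $h_2$ is semi-positive and
$h_2(U,U)=0$. Lemma \ref{split} now applies to (\ref{sum}).
\end{proof}

\section{The involution of the spectral curve}\label{Involution}

By Lemma \ref{ring}, $k\mapsto-k$ defines an involution $\sigma$ of $C_0$
and of $C$, which fixes $\infty$. By the same lemma, the coefficient of
$\p^0$ in $f(L)$ is a character of $R$. It defines a point
$P_0\in C_0\setminus\{\infty\}$.

Fix a general $z\in X$. We regard $F=\psi_0^{-1}\cW_z$ as a fractional
ideal of $R$. Let $F'\subset F$ be the span of the $\psi_i/\psi_0$ with
$i\ge1$. This is a submodule, and $F/F'$ has length one and is supported
at $P_0$. Let $F^\vee$ be the module of rational differentials $\varpi$ on
$C$ such that
\[
 \sum_{\nu(P)=Q}\Res_P(f\varpi)=0
 \qquad\text{for all $Q\in C_0\setminus\{\infty\}$ and $f\in F_Q$}.
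\]
The next lemma is the BKP bilinear identity of \cite{djkm82}, read on the
curve.

\begin{lemma}\label{dual}
There is a $\sigma$-invariant rational differential $\Omega$ on $C$ such
that $F^\vee=\Omega\cdot\sigma^*F'$.
\end{lemma}

\begin{proof}
By (\ref{skew}), $\Psi^\natural\Psi$ commutes with $\p$. It is also fixed
by $\natural$, so it is an even series in $\p$ with constant coefficients.
Multiplying $\Psi$ on the right by its inverse square root, we may assume
that $\Psi^\natural\Psi=1$. This does not change $F$ or $F'$.

Put $\langle f,\tilde f\rangle=\Res f(k)\tilde f(-k)\,dk/k$, where $\Res$
takes the coefficient of $dk/k$. The standard formula
$\Res(Pe^{kx})(\tilde Pe^{-kx})\,dk=\res(P\tilde P^*)$ gives
\[
 \langle\psi_i,\psi_j\rangle
 =\res\big(\p^i\Psi\Psi^\natural\p^{-1}(-\p)^j\big)=\delta_{i0}\delta_{j0}.
\]
Let $\cW'$ be the span of the $\psi_i$ with $i\ge1$. It is orthogonal to
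$\cW_z$. Modulo $\cW'$, every series has order at most $0$, and a series of
order $-n\le0$ pairs non-trivially with $\psi_n$. So $\cW'$ is the whole
orthogonal complement of $\cW_z$.

By Serre duality on $C_0$, the annihilator of $F$ in $\CC((k^{-1}))\,dk$ is
$F^\vee$. The assertion follows with $\Omega=\psi_0(k)\psi_0(-k)\,dk/k$,
which is rational because $F^\vee$ and $F'$ consist of rational elements.
\end{proof}

The use of the Torelli theorem in the following lemma is in the spirit of
Welters \cite{we87}.

\begin{lemma}\label{torelli}
We have $\varphi\varphi^\dagger=1-\sigma$ on $J$.
\end{lemma}

\begin{proof}
By Lemma \ref{dual}, the bundle $\cL_z\otimes\sigma^*\cL_z$ differs from the
canonical bundle by a divisor supported in a finite set independent of
$z$. It takes only countably many values for general $z$, so it is
constant. Thus
\begin{equation}\label{anti}
 (1+\sigma)\varphi=0 .
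\end{equation}

Put $r=1-\varphi\varphi^\dagger$. The $(-1)$-eigenspace of $\iota$ is the
kernel of $\varphi^*h_C$, so $\varphi\iota=\varphi$. It follows that
$r\varphi=-\varphi$ and $r^2=1$. Since $r$ is self-adjoint, it is an
automorphism of the polarized Jacobian. The vector $T=\varphi(U)$ is
non-zero because $\varphi^\dagger T=2U$, and $rT=-T$. If $C$ has genus one,
then $r=\sigma=-1$.

In higher genus the Torelli theorem gives $r=\pm\tau$ for an automorphism
$\tau$ of $C$. As $\tau$ preserves the line $\CC T$, the points $\infty$ and
$\tau(\infty)$ have the same canonical image. Composing with the
hyperelliptic involution if necessary, we may assume that $\tau$ fixes
$\infty$. Its derivative there is $\pm1$. The stabilizer of a point acts
faithfully on the tangent line, so $\tau=1$ or $\tau=\sigma$. Since
$rT=-T$, we have $r=-1$ or $r=\sigma$. In the first case $\varphi$ is
surjective, and (\ref{anti}) gives $\sigma=-1=r$.
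\end{proof}

We define $A:C\to X$ by $A(P)=\varphi^\dagger(P-\infty)$. By (\ref{anti}),
$A(\sigma P)=-A(P)$. Moreover $\cL|_{X\times\{P\}}\cong\cL|_{X\times\{P'\}}$
if and only if $A(P)=A(P')$.

\begin{lemma}\label{pairs}
If $\iota=1$, then every fibre of $A$ contains an even number of fixed
points of $\sigma$.
\end{lemma}

\begin{proof}
\step1 Write $\cE=\bigoplus_{\kappa\in X}\cE^\kappa$, where $\cE^\kappa$ is
the part supported on $A^{-1}(\kappa)$. We claim that $\cS$ is the sum of
its intersections with the $\cE^\kappa$.

Since $\iota=1$ we have $h_2=0$. So the divisor $N$ in the proof of
Proposition \ref{polar} is zero, and $I(z)$ is constant on $X'$, for every
choice of the chain. Choose the chain so that the points of
$A^{-1}(\kappa)$ come last. Then $\cE^\kappa/(\cS\cap\cE^\kappa)$ is a
successive extension of copies of one element of $\Pic^0(X)$, while
$\cS/(\cS\cap\cE^\kappa)$ is a successive extension of other elements.
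There is no non-zero map from the second bundle to the first over $X'$.
So the projection to $\cE^\kappa$ maps $\cS$ into $\cS$, as claimed.

\step2 Take a finite $\sigma$-stable subset of $C_0\setminus\{\infty\}$
which contains the singular points and the images of the fixed points
other than $\infty$. Let $\Pi$ be its preimage in $C$, and let $\hat F$ be
the completion of $F$ along it. By Step 1, $\hat F=\bigoplus\hat F^\kappa$,
according to the partition of $\Pi$ into the sets
$\Pi_\kappa=\Pi\cap A^{-1}(\kappa)$. The completion of $F^\vee$ splits in
the same way, and so does that of $F'$, by Lemma \ref{dual}.

Suppose that $2\kappa=0$, so that $\Pi_\kappa$ is $\sigma$-stable. Let
$i_\kappa$ be the relative dimension of $\hat F^\kappa$ with respect to
$\bigoplus_{P\in\Pi_\kappa}\hat\cO_P$, and put
$\epsilon_\kappa=\dim\hat F^\kappa/\hat F'^\kappa$. The annihilator of
$\hat F^\kappa$ has relative dimension $-i_\kappa$ with respect to the
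regular differentials. Lemma \ref{dual} therefore gives
\[
 -i_\kappa=i_\kappa-\epsilon_\kappa-\sum_{P\in\Pi_\kappa}\ord_P\Omega .
\]
An invariant differential has odd order at a fixed point, and equal orders
at $P$ and $\sigma P$. So the number of fixed points in $\Pi_\kappa$ is
congruent to $\epsilon_\kappa$ modulo $2$.

\step3 We have $\sum\epsilon_\kappa\le1$, and the number of fixed points
other than $\infty$ is odd. So exactly one set $\Pi_{\kappa_0}$ contains an
odd number of them. The divisor of an anti-invariant rational function on
$C$ is $\sigma$-invariant and has odd multiplicity at every fixed point.
Applying $\varphi^\dagger$ to it, we find that the sum of $A(P)$ over all
the fixed points is zero. Hence $\kappa_0=0=A(\infty)$, and the point
$\infty$ makes the number in this fibre even too.
\end{proof}

\section{The first main theorem}\label{Main1}

\begin{theorem}\label{T1}
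Let $(X,\Theta)$ be an indecomposable principally polarized complex Abelian
variety, and let $U$, $V$ be linearly independent vectors. Suppose that
$\theta$ solves the Novikov--Veselov equation, or only that
$\p_x\p_y+c-2\wp_{UV}$ is free of logarithms for some $c$. Then $(X,\Theta)$
has an automorphism $\iota$, with $\iota^2=1$ and $\iota U=U$, for which one
of the following holds\,{\rm :}
\begin{enumerate}
\item[(a)] $\iota=1$, and $(X,\Theta)$ is the Prym variety of an irreducible
curve\,{\rm ;}
\item[(b)] $\iota\ne1$, and the subvariety $(1+\iota)X$ is isogenous to the
Prym variety of a ramified double cover of smooth curves\,{\rm ;}
\item[(c)] $\iota V=-V$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{NVlog}, $H$ is free of logarithms. If some $\Delta_n$
vanishes identically, Lemma \ref{terminate} gives (c). Otherwise we take
$\iota$ from Proposition \ref{polar}. The map $\varphi$ restricts to an
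isogeny from $(1+\iota)X$ onto $\varphi(X)$, and $\varphi(X)=(1-\sigma)J$ by
Lemma \ref{torelli}. This gives (b) when $\iota\ne1$.

Suppose that $\iota=1$. Then $\varphi$ identifies $\CC^g$ with the
anti-invariant part of the tangent space of $J$, and $h$ with
$\frac12h_C$. By Lemma \ref{pairs} we can group the fixed points of $\sigma$
into pairs with the same image under $A$. Let $\hat C$ be the resulting
nodal curve.

Regard a chain $\gamma$ on $C$ as a linear form on the holomorphic
differentials. If $\gamma$ becomes closed in $\hat C$, then
$\varphi^\dagger\gamma\in\Lambda$, because $A$ factors through $\hat C$. So
\[
 (1-\sigma)\gamma=\varphi\varphi^\dagger\gamma\in\varphi(\Lambda).
\]
Thus $\varphi(\Lambda)$ contains the lattice (\ref{lattice}). Both lattices
are unimodular for the imaginary part of $\frac12h_C$, so they coincide.
This proves (a).
\end{proof}

\begin{cor}\label{char}
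Suppose that $(X,\Theta)$ has no automorphism of order two other than $-1$,
or that $U$ is tangent to no proper Abelian subvariety. If $\theta$ solves
the Novikov--Veselov equation, then $(X,\Theta)$ is the Prym variety of an
irreducible curve. In particular it lies in the closure of the locus of
Prym varieties of double covers with two branch points.
\end{cor}

\begin{remark}
The case $(a,b)=(1,0)$ gives a criterion in terms of theta constants. By
(\ref{hirota}), the relation (\ref{NVwp}) holds as soon as
\[
 \big(\p_U^3\p_V-\p_V\p_W+3c\,\p_U^2+c'\big)f(0)=0
\]
for some constant $c'$ and for $f$ running through a basis of the $2^g$
theta functions of the second order.
\end{remark}

\section{The second main theorem}\label{Main2}

Let $G$ be a curve of genus two with simple Jacobian, and let
$P_1,\dots,P_6$ be its Weierstrass points. We put
\[
 B=J(G)/\langle P_2-P_1\rangle ,
\]
and denote by $D\subset B$ the image of $G$ under $P\mapsto P-P_1$. This is
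an irreducible symmetric curve with $D^2=4$. So $\cM=\cO_B(D)$ is a
polarization of type $(1,2)$, and $h^0(\cM)=2$.

The curve $D$ has an ordinary node at the origin, the image of $P_1$ and
$P_2$. It passes simply through four other points of order two, the images
of $P_3,\dots,P_6$. It contains no further point of order two, since $2P$ is
never equivalent to $P_1+P_2$.

We represent sections by canonical theta functions on the tangent space
$T_B$. The Lefschetz formula for $-1$ (\cite{bl04}, Chap.\ 4) shows that the
dimensions of the spaces of even and of odd sections of $\cM$ differ by
$\frac14(12-4)=2$. So all sections of $\cM$ are even. They have odd
multiplicity at the images of $P_3,\dots,P_6$, which we call the {\it odd}
points, and even multiplicity at the other twelve points of $B[2]$. Since
$D^2=4$, the odd points are the only base points of $|\cM|$, and two members
of the pencil meet transversally there. By the same formula, $\cM^2$ has
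six independent even sections and two independent odd ones.

\begin{lemma}\label{evenlemma}
Let $U$ and $V$ be tangent to the two branches of $D$ at the origin. Each
of the linear forms $f\mapsto\p_U^3\p_Vf(0)$ and $f\mapsto\p_V^3\p_Uf(0)$ on
$H^0(B,\cM^2)$ is a linear combination of $f(0)$ and the second derivatives
of $f$ at $0$.
\end{lemma}

\begin{proof}
All these forms vanish on odd sections. So it is enough to show that the
two forms vanish on the space $\varGamma_{00}$ of even sections with
multiplicity at least four at $0$.

For $e\in B[2]$, the product of two sections of the translate $t_e^*\cM$ is
an even section of $\cM^2$. With $e=0$ we obtain a section which does not
vanish at $0$. With $e$ odd we obtain sections vanishing at $0$ with
arbitrary quadratic term. Hence $\dim\varGamma_{00}=6-4=2$.

The group of translations preserving $\cM$ has order four. So among the
twelve even points we can choose $e_1=0$, $e_2$, $e_3$ such that the bundles
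$t_{e_i}^*\cM$ are pairwise non-isomorphic. Each of them has a non-zero
section $s_i$ vanishing at $0$, necessarily to order at least two. The
squares $s_i^2$ lie in $\varGamma_{00}$, and no two are proportional. After
rescaling,
\[
 s_2^2-s_3^2=s_1^2 .
\]

Let $q_i$ be the quadratic term of $s_i$, in the coordinates $x$, $y$ dual to
$U$, $V$. Since $s_1$ defines $D$, the form $q_1$ is a non-zero multiple of
$xy$. From $(q_2-q_3)(q_2+q_3)=q_1^2$ we see that $q_2$ is either a multiple
of $xy$, or a combination of $x^2$ and $y^2$. In both cases $q_1^2$ and
$q_2^2$ contain neither $x^3y$ nor $xy^3$. As $s_1^2$ and $s_2^2$ span
$\varGamma_{00}$, the lemma follows.
\end{proof}

\begin{lemma}\label{oddlemma}
Let $U$ be tangent to $D$ at an odd point. There is a vector $W_1\in T_B$,
not proportional to $U$, such that $\p_U^3f(0)=\p_{W_1}f(0)$ for all
$f\in H^0(B,\cM^2)$.
\end{lemma}

\begin{proof}
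Let $s$, $\tilde s$ be a basis of $H^0(\cM)$. For each $z$, the function
\[
 z'\mapsto s(z+z')\tilde s(z-z')-\tilde s(z+z')s(z-z')
\]
is an odd section of $\cM^2$, with differential
$2(\tilde s\,ds-s\,d\tilde s)(z)$ at $0$. These differentials span $T_B^*$,
because $s/\tilde s$ is a non-constant function on a simple surface. So
$f\mapsto df(0)$ is an isomorphism on the two-dimensional space of odd
sections. This gives $W_1$, since on even sections both sides vanish.

Now let $e$ be the given odd point. Take instead for $s$, $\tilde s$ a basis
of $H^0(t_e^*\cM)$, with $s$ defining $D-e$. A holomorphic differential on
$G$ which vanishes at a Weierstrass point does so to order exactly two.
Hence $s(xU)$ has a zero of order exactly three at $x=0$, while
$\tilde s(xU)$ has a simple zero. The section
$f=\tilde s\,\p_Us-s\,\p_U\tilde s$ of $\cM^2$ therefore has $\p_Uf(0)=0$ and
$\p_U^3f(0)\ne0$. So $W_1$ is not proportional to $U$.
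\end{proof}

\begin{theorem}\label{T2}
Let $(a,b)\ne(0,0)$.
\begin{enumerate}
\item[(1)] For every $g\ge9$ there is a family, with
$3+\frac12(g-1)(g-2)$ moduli, of principally polarized Abelian varieties of
dimension $g$ whose very general member is indecomposable, lies outside
$\mathcal P_g$, and has a theta function solving the Novikov--Veselov
equation.
\item[(2)] For every $g\ge10$ there is such a family, with
$4+\frac12(g-2)(g-3)$ moduli, for which the three vectors $U$, $V$, $W$ are
linearly independent.
\end{enumerate}
\end{theorem}

\begin{proof}
We use the standard gluing construction (see \cite{de88}, and \cite{bl04},
Chap.\ 12). Let $B_1$ and $B_2$ be polarized Abelian varieties whose
polarizations have isomorphic kernels. The quotient of $B_1\times B_2$ by
the graph of an anti-symplectic isomorphism of these kernels is principally
polarized. It contains $B_1$ and $B_2$, and induces on them the given
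polarizations.

\step1 For (1), take $B_1=B$, and let $B_2$ be simple, of dimension $g-2$
and type $(1,\dots,1,2)$. The only non-zero proper Abelian subvarieties of
the quotient $X$ are $B$ and $B_2$. Neither is principally polarized, so $X$
is indecomposable.

Let $U$, $V$ be as in Lemma \ref{evenlemma}. For every $z$, the restriction
of $f_z$ to $T_B$ is a section of $\cM^2$. Any homogeneous operator of the
second order on $T_B$ can be written as $\p_V\p_{W_1}-3c_1\p_U^2$, and also
as $\p_U\p_{W_2}-3c_2\p_V^2$. So Lemma \ref{evenlemma} and (\ref{hirota})
give, on the whole of $X$,
\begin{equation}\label{two}
\begin{aligned}
 Q_{UUUV}+3c_1\wp_{UU}&=\wp_{VW_1}+\text{constant},\\
 Q_{VVVU}+3c_2\wp_{VV}&=\wp_{UW_2}+\text{constant},
\end{aligned}
\end{equation}
for suitable $W_1,W_2\in T_B$ and constants $c_1$, $c_2$.

We claim that $c_1=c_2$. Differentiating (\ref{two}), we obtain (\ref{NVwp})
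for $(a,b,c)=(1,0,c_1)$ and for $(a,b,c)=(0,1,c_2)$. By Proposition
\ref{NVlog}, $\rho=0$ for both values of $c$, and so $(c_1-c_2)(1/p)'=0$. If
$p'$ vanished identically, then through a general point of $\Theta$ there
would pass a straight line contained in $\Theta$ and parallel to $T_B$. As
$B$ is simple, $\Theta$ would be invariant under $B$, which is impossible.

Thus $c_1=c_2$, and (\ref{NVwp}) holds with $c=c_1$ and $W=aW_1+bW_2$.

\step2 For (2) we may assume by symmetry that $a\ne0$. Take
$B_1=B\times E$, where $E$ is an elliptic curve with a polarization of
degree two. Let $B_2$ be simple, of dimension $g-3$ and type
$(1,\dots,1,2,2)$. If the quotient $X$ were decomposable, one of the factors
would be $B$, $E$ or $B\times E$. None of these is principally polarized.

Let $U$ and $W_1$ be as in Lemma \ref{oddlemma}, and let $V\ne0$ be tangent
to $E$. The restriction of $f_z$ to $T_B\times T_E$ is a sum of products of
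a section of $\cM^2$ and a section of $\cO_E(4\cdot0)$. The latter bundle has
only one odd section up to scalars, and its zero at the origin is simple.
So there is a multiple $W_2$ of $V$ such that $\p_V^3-\p_{W_2}$ kills all its
sections at $0$. Therefore
\[
 \p_V(\p_U^3-\p_{W_1})f_z(0)=0,\qquad \p_U(\p_V^3-\p_{W_2})f_z(0)=0 .
\]
These are the relations (\ref{two}) with $c_1=c_2=0$. So (\ref{NVwp}) holds
with $c=0$ and $W=aW_1+bW_2$, and $U$, $V$, $W$ are linearly independent.

\step3 It remains to count moduli. The curve $G$ has three, $E$ has one, and
$B_2$ has $\frac12n(n+1)$, where $n=\dim B_2$. Very general choices make $B$
and $B_2$ simple. A given $X$ arises from at most countably many choices, so
the two families have the stated dimensions. These exceed $3g$ for $g\ge9$
and for $g\ge10$, respectively. Since $\mathcal P_g$ is closed and has
dimension at most $3g$, a very general member lies outside it.
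\end{proof}

\begin{remark}
Both exceptional cases of Theorem \ref{T1} thus occur outside the Prym
locus. In the first family, an involution fixing $U$ is the identity on the
simple surface $B$, and so it fixes $V$ as well; this is case (b). In the
second family, the reflection which is $-1$ on $E$ and $+1$ on its
complement is of the kind described in (c). By Proposition \ref{NVlog}, the
operator $H$ is free of logarithms in all these examples.
\end{remark}

\end{document}
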